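# The sharp Hölder threshold in Calderón's problem with local data

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge3$, a scalar conductivity of class $C^\alpha$, $\alpha>1/2$, is determined by voltage and current measurements on an arbitrarily small open part of the boundary. The exponent is sharp: whenever the measurement set is not dense in the boundary, uniqueness fails for every $\alpha<1/2$.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge3$, be a bounded connected Lipschitz domain, and let $\Gamma\subset\partial\Omega$ be nonempty and relatively open. The local Dirichlet-to-Neumann map of a conductivity $\gamma>0$ is the symmetric form defined by
$$\langle\Lambda^\Gamma_\gamma f,f\rangle=\min\Big\{\int_\Omega\gamma|\nabla u|^2:\ u|_{\partial\Omega}=f\Big\},\qquad f\in H^{1/2}(\partial\Omega),\quad \operatorname{supp}f\subset\Gamma .$$
Calderón's problem [1] asks whether these data determine $\gamma$. His original question is the case $\Gamma=\partial\Omega$.

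**Theorem 1.** *Let $\alpha>1/2$, and let $\gamma_1,\gamma_2\in C^\alpha(\overline\Omega)$ be positive. If $\Lambda^\Gamma_{\gamma_1}=\Lambda^\Gamma_{\gamma_2}$, then $\gamma_1=\gamma_2$.*

**Theorem 2.** *If $\overline\Gamma\ne\partial\Omega$, there are distinct positive $\gamma_1,\gamma_2\in\bigcap_{\alpha<1/2}C^\alpha(\overline\Omega)$ with $\Lambda^\Gamma_{\gamma_1}=\Lambda^\Gamma_{\gamma_2}$.*

### Previous results

*Full data.* Sylvester and Uhlmann [2] proved uniqueness for smooth conductivities. Haberman and Tataru [3] reached $C^1$, and Caro and Rogers [4] reached Lipschitz regularity. Uniqueness in $W^{1,n}$ is due to Haberman [5] for $n=3,4$, and to Chen, Jiang, Liu and Tao [6] in higher dimensions. Reconstruction is known for $H^{3/2,2n}$ conductivities equal to one near the boundary (Tarikere [7]) and for Lipschitz conductivities [8]. All these results require a full derivative. In the opposite direction, [9] gives a bounded measurable counterexample in dimension three. Jeznach [10] proved unique continuation for scalar $C^\alpha$ coefficients with $\alpha>2/3$, and asked whether Calderón uniqueness holds for Hölder conductivities.

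*Partial data.* The results of [11–14] impose geometric conditions on the domain or on the measurement sets. The recent preprint [15] treats an arbitrary patch for $C^\infty$ Riemannian metrics. Daudé, Kamran and Nicoleau [16] gave local-data counterexamples for *anisotropic* Hölder coefficients.

With full data, Theorem 1 goes almost half a derivative below the Lipschitz class and allows nowhere differentiable conductivities. For an arbitrary patch, I know of no earlier uniqueness theorem for any full class $C^k$ with $k<\infty$. Theorems 1 and 2 together locate the threshold of the local problem. The endpoint $\alpha=1/2$, and the full-data problem for $\alpha\le1/2$, are not settled here.

The exponent $1/2$ also governs unique continuation for the Monge–Ampère equation [17]. Two December 2026 preprints [18, 19] concern closely related questions. I have not had access to their full texts and cannot rule out overlap with them.

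### Method

We glue the two Green functions into a kernel $K(x,y)$ that solves the first equation in $x$ and the second in $y$. The proof then has three steps.

1. A Hartogs-type lemma, with barriers given by negatively curved metrics, continues $K$ to all nearby pairs $x\neq y$ (Section 3).
2. A Morawetz identity for $\Delta_x-\Delta_y$ shows that $K$ grows at most polynomially at the diagonal (Section 4). It gains a derivative along the diagonal, which allows every $\alpha>1/2$.
3. The kernel defines an invertible local operator of finite order between the two spaces of solutions. This operator must be the identity (Section 5).

The idea of continuing a mixed Green kernel and using it to transfer solutions comes from [15]; see also [20]. No result of those papers is used. The estimate in step 2 is related in spirit to the Pestov-type estimates of [21] and to the averaging in [3]. Theorem 2 combines the mechanism of [16] with a scalar version of the mode-exchange constructions of Pliś, Miller and Meshkov [22–24].

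## 2. Preliminaries and reduction to a local statement

In Sections 2–5 we fix $1/2<\alpha<1$. Write $L=\operatorname{div}\gamma\nabla$ and $L_j=\operatorname{div}\gamma_j\nabla$. We freely use the interior $C^{1,\alpha}$ estimates for weak solutions [25, Chapter 8]. Fix a radial mollifier $\omega$ supported in the unit ball, and put $\omega_\delta=\delta^{-n}\omega(\cdot/\delta)$ and $f_\delta=f*\omega_\delta$.

Let $\Psi$ be a Möbius map with stretch factor $|\Psi'|$. Composition with $\Psi$ carries the Dirichlet form of $\gamma$ to that of $|\Psi'|^{n-2}\gamma\circ\Psi$. It therefore carries solutions to solutions, and fundamental solutions to fundamental solutions.

Call a smooth function $\varphi$ *admissible* at a point if $\nabla\varphi\neq0$ there and, with $\nu=\nabla\varphi/|\nabla\varphi|$,
$$\varphi''(\nu,\nu)+\varphi''(e,e)>0\quad\text{for all unit vectors }e\perp\nu .$$
If $f$ has no critical points on a compact set, then $e^{\lambda f}$ is admissible there for large $\lambda$.

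**Lemma 2.1.** *Let $\gamma\in C^\alpha$ be positive and let $\varphi$ be admissible at $x_0$. There is a ball $B$ about $x_0$ such that, for large $\tau$ and all $u\in H^1_0(B)$ extended by zero,*
$$\|e^{\tau\varphi}u\|_{H^1}\le C\tau\|e^{\tau\varphi}Lu\|_{H^{-1}(\mathbb R^n)} .$$

*Proof.* We may take $\varphi\in C_c^\infty(\mathbb R^n)$. Put $h=1/\tau$, $P=h^2e^{\tau\varphi}\Delta e^{-\tau\varphi}$ and $\|v\|_{H^s_h}=\|(1-h^2\Delta)^{s/2}v\|_2$. Hörmander's estimate for admissible weights [26, Theorem 8.3.1] states that $h^{1/2}\|v\|_{H^2_h}\le C\|Pv\|_2$ for $v$ supported near $x_0$.

Apply it to $\chi(1-h^2\Delta)^{-1/2}v$, where $v$ is supported in $\overline B$ and $\chi=1$ near $\overline B$. The commutator and cutoff errors are $O(h)\|v\|_2$, so
$$h^{1/2}\|v\|_{H^1_h}\le C\|Pv\|_{H^{-1}_h}.$$
Now take $v=e^{\tau\varphi}u$ and use
$$\Delta u=\gamma_h^{-1}Lu+\operatorname{div}\big((1-\gamma/\gamma_h)\nabla u\big)+\gamma\nabla(\gamma_h^{-1})\cdot\nabla u .$$
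Since $|\gamma-\gamma_h|+h|\nabla\gamma_h|\le Ch^\alpha$, the last two terms contribute $O(h^\alpha)\|v\|_{H^1_h}$. They are absorbed because $\alpha>1/2$. Multiplication by $\gamma_h^{-1}$ is uniformly bounded on $H_h^{-1}$. Converting to the usual norms finishes the proof. ∎

The usual cutoff argument now gives *unique continuation*: a solution on a connected open set that vanishes on a nonempty open subset vanishes identically. Lemma 2.1 and the interior bounds for $u$ and $\nabla u$ also hold for Hilbert-space-valued functions, by summing squares over an orthonormal basis.

A *bisolution* on an open subset of $\mathbb R^n\times\mathbb R^n$ is a continuous function $K(x,y)$ that solves $L_1K=0$ in $x$ and $L_2K=0$ in $y$. Interior estimates and unique continuation hold for bisolutions, by applying them in each variable on products of balls.

Let
$$\mathcal C=\{|x-e_n|\le1\}=\{|x|^2\le2x_n\},\qquad Q=(-\ell,\ell)^n,\quad 0<\ell<1 .$$

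**Proposition 2.2.** *Let $\gamma_1,\gamma_2\in C^\alpha(\mathbb R^n)$ be bounded above and below by positive constants. Let $G_j$ be a symmetric fundamental solution of $-L_j$ in $Q$, continuous off the diagonal, with $|G_j(x,y)|\le C|x-y|^{2-n}$. If $\gamma_1=\gamma_2$ on $Q\setminus\mathcal C$ and $G_1=G_2$ on $(Q\setminus\mathcal C)^2$, then $\gamma_1=\gamma_2$ near $0$.*

**Proof of Theorem 1, assuming Proposition 2.2.**

*Boundary values.* Suppose that $\gamma_2\le\theta\gamma_1$, with $\theta<1$, near some $p\in\Gamma$. Choose $f_k\rightharpoonup0$ of unit $H^{1/2}$ norm, supported in a smaller neighbourhood of $p$ in $\Gamma$. The corresponding $L_1$-solutions $u_k$ tend to zero in $L^2(\Omega)$, so their energies are bounded below. By Caccioppoli's inequality, their energies away from the supports of the $f_k$ tend to zero. Hence
$$\langle\Lambda^\Gamma_{\gamma_2}f_k,f_k\rangle\le\int\gamma_2|\nabla u_k|^2\le\theta\langle\Lambda^\Gamma_{\gamma_1}f_k,f_k\rangle+o(1),$$
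a contradiction. By symmetry, $\gamma_1=\gamma_2$ on $\Gamma$.

*Green functions.* Push a small Lipschitz graph compactly contained in $\Gamma$ outwards. This gives a domain $\widetilde\Omega\supset\Omega$ such that $U_0=\widetilde\Omega\setminus\overline\Omega$ is nonempty and connected. Extend $\gamma_1$ as a positive $C^\alpha$ function, and put $\gamma_2=\gamma_1$ on $U_0$. Both coefficients are locally $C^\alpha$ in $\widetilde\Omega$. Their Dirichlet Green functions $G_j$ are symmetric, continuous off the diagonal, and $O(|x-y|^{2-n})$ [27].

Given $F\in C_c^\infty(U_0)$, replace $G_1F$ inside $\Omega$ by the $L_2$-solution with the same trace. Equality of the local maps shows that the result is $G_2F$. Thus $G_1=G_2$ on $U_0^2$.

*Propagation.* Let $U\subset\widetilde\Omega$ be the component of the interior of $\{\gamma_1=\gamma_2\}$ that contains $U_0$. Unique continuation in each variable gives $G_1=G_2$ on $U^2$. If $U\ne\widetilde\Omega$, some ball in $U$, compactly contained in $\widetilde\Omega$, touches $\partial U$ at a point $p$. A Möbius map sends this ball to the exterior of $\mathcal C$ and sends $p$ to $0$. Proposition 2.2 gives $\gamma_1=\gamma_2$ near $p$, a contradiction. ∎

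Sections 3–5 prove Proposition 2.2.

## 3. Continuation of the mixed kernel

Let $\mathcal O=\{(x,y)\in Q^2:x\ne y\}$ and $W_0=\mathcal O\setminus\mathcal C^2$. Define
$$K(x,y)=\begin{cases}G_1(x,y),&y\notin\mathcal C,\\ G_2(x,y),&x\notin\mathcal C.\end{cases}$$
By hypothesis, this is a well-defined bisolution on $W_0$.

### 3.1 A Hartogs lemma

**Lemma 3.1.** *Let $\varphi_1,\varphi_2$ be admissible at $x_0,y_0$, respectively, and vanish there. Every bisolution defined near $(x_0,y_0)$ on $\{\varphi_1(x)+\varphi_2(y)>0\}$ extends to a full neighbourhood of that point.*

*Proof.* Translate each variable so that $x_0=y_0=0$, and call the bisolution $K$. For small $\varepsilon>0$, the functions $\theta_j=\varphi_j-\varepsilon|\cdot|^2$ are admissible. Fix a small ball $B$ on which Lemma 2.1 holds for both, and take $\chi\in C_c^\infty(B)$ equal to one near $0$.

On $\operatorname{supp}\nabla\chi$ we have $\varphi_2\ge\theta_2+4c$ for some $c>0$. Choose a smooth $\beta$ equal to one on $\{\theta_2\ge-c\}$ and to zero on $\{\theta_2\le-2c\}$. For $x$ in a small ball $B'$ on which $|\varphi_1|<c$, put
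$$f(x)=\beta\,[L_2,\chi]K(x,\cdot)\in H^{-1}(\mathbb R^n).$$
This uses only known values of $K$, and $f$ is a Hilbert-space-valued $L_1$-solution.

Let $w_\tau(x)\in H^1_0(B)$ minimize $\|e^{\tau\theta_2}(L_2w-f(x))\|_{H^{-1}(\mathbb R^n)}$. By Lemma 2.1, the minimizer exists and is a bounded linear function of $f(x)$. Hence $w_\tau$ and the residual
$$E_\tau(x)=e^{\tau\theta_2}(L_2w_\tau(x)-f(x))$$
are $L_1$-solutions in $x$.

For $s>0$, use the competitor $w=\chi_s\chi K(x,\cdot)$. Here $\chi_s$ is a smooth function of $\theta_2+\varphi_1(x)$, equal to zero below $s$ and to one above $2s$. Then $L_2w-f(x)$ is bounded in $H^{-1}$ and supported in $\{\theta_2+\varphi_1(x)\le2s\}$. Thus
$$\|E_\tau(x)\|\le\|e^{\tau\theta_2}(L_2w-f(x))\|\le C_se^{\tau(3s-\varphi_1(x))}. \tag{3.1}$$
Interior estimates give the same bound for $\nabla_xE_\tau$, with $4s$ in place of $3s$.

Apply Lemma 2.1 in $x$, with weight $\theta_1$, to $E_\tau$ times a cutoff in $B'$ equal to one near $0$. Where the cutoff varies, $\theta_1-\varphi_1$ is bounded above by a negative constant. Taking $s$ small, we obtain
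$$\|E_\tau(x)\|\le Ce^{-c'\tau}$$
for some $c'>0$, uniformly for $x$ near $0$.

Since $e^{\tau\theta_2}L_2(w_{\tau+1}-w_\tau)=e^{-\theta_2}E_{\tau+1}-E_\tau$, Lemma 2.1 in $y$ gives
$$\|e^{\tau\theta_2}(w_{\tau+1}-w_\tau)\|_{H^1}\le C\tau e^{-c'\tau}.$$
So, as $\tau\to\infty$ through the integers, $w_\tau(x)$ converges in $H^1$ near $y=0$, uniformly for $x$ near $0$. Since $f(x)$ vanishes near $y=0$, the limit is a bisolution.

Finally, apply Lemma 2.1 and (3.1) to $w_\tau-w$. This shows that the limit equals $K$ where $\varphi_1+\theta_2>4s$. Let $s\to0$ and use unique continuation. ∎

### 3.2 A maximum principle for the singular set

Put $Y=-(e_n,e_n)$. Call an open set $W\subset\mathcal O$ *downward closed* if $p\in W$, $t>0$ and $p+tY\in\mathcal O$ imply $p+tY\in W$. The set $W_0$ is downward closed, and every ray in direction $Y$ enters $W_0$ before leaving $\mathcal O$.

By unique continuation, any two extensions of $K$ to downward closed sets containing $W_0$ agree on their common domain. Hence there is a largest such set $W$. Its complement $Z=\mathcal O\setminus W$ is relatively closed and lies in $\mathcal C^2$.

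**Lemma 3.2.** *Let $F(x,y)=\varphi_1(x)+\varphi_2(y)$. Then $F|_Z$ has no local maximum at a point $p$ where both $\varphi_j$ are admissible and $YF>0$.*

*Proof.* At such a maximum, $K$ would be defined on $\{F>F(p)\}$ near $p$. Lemma 3.1 extends it to a box $\mathcal B=\{q+tY:q\in\Sigma,\ |t|<t_0\}$, where $\Sigma$ is a small piece of the level set through $p$.

Every point of $W\cap\mathcal B$ is joined within that set to $\{F>F(p)\}$ by a segment in direction $Y$. So the extension agrees with $K$ on $W\cap\mathcal B$. Since $W\cup\mathcal B$ is downward closed, this contradicts maximality. ∎

Call $\psi\in C^\infty(\mathbb R)$ a *profile* if $\psi'<0<\psi''$ and $\int_0^\infty e^\psi=\infty$. The metric $g=e^{2\psi(x_n)}dx^2$ on $\mathbb R^n$ is then complete. A plane making angle $\vartheta$ with $e_n$ has sectional curvature
$$-e^{-2\psi}\big(\psi''\cos^2\vartheta+\psi'^2\sin^2\vartheta\big)<0. \tag{3.2}$$
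By the Cartan–Hadamard theorem, the distance $d=d_g(x,y)$ is smooth off the diagonal. Put
$$D=\nabla_x+\nabla_y\qquad\text{(Euclidean gradients)}.$$
Translating the minimizing geodesic and differentiating its length gives
$$Yd>0,\qquad |Dd|\le d\max|\psi'|, \tag{3.3}$$
where the maximum is taken along the geodesic.

Identify the tangent spaces along this geodesic by parallel transport, and let $\perp$ denote normal components. If the curvature along it is at most $-\kappa$, the second variation formula gives
$$\operatorname{Hess}d\big((\xi,\xi'),(\xi,\xi')\big)\ge\int_0^d\big(|\mathcal J'|^2+\kappa|\mathcal J|^2\big), \tag{3.4}$$
where $\mathcal J$ is the Jacobi field with end values $\xi^\perp$ and $\xi'^\perp$.

**Lemma 3.3.** *For every profile, $d|_Z$ has no local maximum.*

*Proof.* At a given $p=(x_0,y_0)\in Z$, the right side of (3.4) is at least $c(|\xi^\perp|^2+|\xi'^\perp|^2)$ for some $c>0$. In normal coordinates $\xi$ at $x_0$, set
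$$\varphi_1(\xi)=\langle\nabla^g_xd(p),\xi\rangle+\tfrac c2|\xi^\perp|^2-\tfrac c8|\xi|^2,$$
and define $\varphi_2$ likewise at $y_0$. Then $\varphi_1+\varphi_2\le d-d(p)$ near $p$, with equal values and gradients at $p$.

The trace of $\operatorname{Hess}_g\varphi_j$ on any two-plane containing the gradient is $c/2$. In the formula
$$\operatorname{Hess}_g\varphi=\varphi''-d\psi\otimes d\varphi-d\varphi\otimes d\psi+(\nabla\psi\cdot\nabla\varphi)I,$$
the last three terms have total trace zero on such a plane. So both $\varphi_j$ are admissible. Apply (3.3) and Lemma 3.2. ∎

### 3.3 Removing the singular set

**Proposition 3.4.** *The set $Z$ is disjoint from a neighbourhood of $(0,0)$.*

*Proof. Step 1.* We claim that, for some $C_0$ and all $(x,y)\in Z$ near $(0,0)$,
$$|x-y|\le C_0\min(x_n,y_n). \tag{3.5}$$
Otherwise, after possibly exchanging the variables, there are $(x^k,y^k)\in Z$ tending to $(0,0)$ with $x^k_n/|x^k-y^k|\to0$. Translate horizontally and dilate, so that a subsequence of these points converges to $(0,y_0)$ with $|y_0|=1$. The rescaled sets $Z_k$ lie in $\{x_n,y_n\ge0\}$ and still satisfy Lemma 3.2.

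Choose $b$ with $b_n<0$ such that the line through $b$ and $y_0$ misses $0$. There is a thin ellipsoid $\mathcal E=\{f_2>0\}$ centred at $b$, with $f_2$ quadratic, $y_0\in\mathcal E$ and $0\notin\overline{\mathcal E}$. Let $B$ be a small ball about $0$ whose closure misses $\overline{\mathcal E}$. Put $f_1(x)=-x_n-|x|^2$ and
$$F=(e^{\lambda f_1(x)}-1)+\theta(e^{\lambda f_2(y)}-1).$$

Work in $(\overline B\times\overline{\mathcal E})\cap\{x_n,y_n\ge0\}$. For large $\lambda$, both summands are admissible there. For $\theta>0$ then chosen small, $YF>0$ there, and $F\le0$ on the part of $\partial(B\times\mathcal E)$ in this set. But $F(0,y_0)>0$. So for large $k$, $F$ has an interior maximum on $Z_k\cap(\overline B\times\overline{\mathcal E})$. This contradicts Lemma 3.2 and proves (3.5).

*Step 2.* Put $Z^a=Z\cap\{x_n+y_n\le a\}$. Since $Z\subset\mathcal C^2$, for small $a>0$ this set is relatively compact in the neighbourhood where (3.5) holds. On its face $x_n+y_n=a$ we have $\min(x_n,y_n)\ge a_1:=a/(2+C_0)$.

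Take any profile with $\psi(s)=-\log s$ for $s\ge a_1$. By (3.5), $d\le C_0$ on that face. Also $d=0$ on the diagonal. Lemma 3.3 therefore gives $d\le C_0$ on all of $Z^a$.

If $x_n<a_1/4$, then
$$d(x,y)\ge e^{\psi(a_1/2)}\min(|x-y|,a_1/4).$$
We can choose the profile with $\psi(a_1/2)$ arbitrarily large. Hence $Z^a\cap\{x_n<a_1/4\}$ is empty. ∎

## 4. Polynomial growth at the diagonal

Fix a small $\rho_0>0$ such that $K$ is now defined off the diagonal in $B(0,4\rho_0)^2$. Put $a=\rho_0^2/4$, so that $\mathcal C\cap\{x_n\le a\}\subset B(0,\rho_0)$. Define
$$\mathcal M(s,\lambda)=1+\sup\{|K(x,y)|:\ |x|\le2\rho_0,\ x_n\le s,\ e^{-\lambda}\le|x-y|\le\rho_0\}.$$
This quantity is finite and nondecreasing in both variables. The main estimate of the paper is the following.

**Proposition 4.1.** *There are $\eta\in(0,1/10)$, $C$ and $\lambda_0$ such that, for $\lambda\ge\lambda_0$ and $s_\pm\in[-2a,a]$,*
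$$\mathcal M\Big(\frac{s_++s_-}2-\lambda^{-3/4},\lambda\Big)\le e^{C\lambda}\max_\pm\mathcal M\big(s_\pm,(1\pm\eta)\lambda\big).$$

### 4.1 Geometry

Denote the two quantities in the maximum by $\mathcal M_\pm$. By monotonicity, we may assume $s_--s_+>2\lambda^{-3/4}$. Let $\psi_0$ be the affine function with $\psi_0(s_\pm)=(1\pm\eta)\lambda$. Its slope is $-N$, where $2\eta\lambda\le N\le\lambda^2$. Choose a profile with
$$\psi(s)=\psi_0(s)+s^2-5\quad\text{on }[-1,1],$$
and let $g$ and $d$ be its metric and distance. Put
$$r(x)=e^{-\psi(x_n)},\qquad \varepsilon=e^{-(1-2\eta)\lambda},\qquad E=e^{3\eta\lambda}.$$

We write $X\lessapprox X'$ if $X\le C_1E^{C_2}X'$, where $C_2$ depends only on $n$, and $C_1$ only on $n,\alpha,\gamma_1,\gamma_2$. We take $\eta$ small in terms of $n$ and $\alpha$, and then $\lambda$ large. In this way, each of the finitely many factors $C_1E^{C_2}\varepsilon^{\alpha-1/2}$ that occur is as small as we wish.

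On the slab $s_+-3/N\le x_n\le s_-+2/N$, we have
$$\varepsilon/E\le r\le\varepsilon,\qquad 1\le|\psi'|\le E,\qquad\psi''=2.$$
By (3.2), the curvature there lies between $-\varepsilon^2E^2$ and $-\kappa$, where $\kappa=\varepsilon^2/E^2$. Define
$$\begin{aligned}\mathcal R&=\{|x|\le2\rho_0,\ \ s_+-1/N\le x_n\le s_-,\ \ |x-y|\le\varepsilon\},\\ \mathcal R'&=\{|x|\le3\rho_0,\ \ s_+-2/N\le x_n\le s_-+1/N,\ \ |x-y|\le2\varepsilon\}.\end{aligned}$$
For $(x,y)\in\mathcal R'$, the function $\psi$ varies by only $O(\varepsilon E)$ on $B(x,20\varepsilon)$. So the geodesic from $x$ to $y$ stays in the slab and has Euclidean length $O(\varepsilon)$, and
$$\frac{|x-y|}{2r(x)}\le d(x,y)\le\frac{2|x-y|}{r(x)}\le4E. \tag{4.1}$$

### 4.2 A Morawetz estimate outside a tube

Write $\mathbf\Delta v=(\Delta_xv,\Delta_yv)$ for the pair of Euclidean Laplacians. The next estimate requires no boundary condition on the tube $\{d=R\}$.

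**Lemma 4.2.** *Let $1\le R\le2$, $t=d-R$ and $n\le k\le n+20$. For smooth $v$ supported in $\mathcal R'$,*
$$\int_{t>0}\big(t^{k-2}|v|^2+t^k|Dv|^2\big)\,dx\,dy\lessapprox\varepsilon^2\int_{t>0}t^{k+1}|\mathbf\Delta v|^2\,dx\,dy .$$

*Proof.* We first work in the metric $g$, with a smooth real function $u$ supported in $\mathcal R'$. Integrals are over $\{t>0\}$, with the Riemannian product measure. Using parallel transport, put
$$\xi=\nabla_x^gu,\qquad\xi'=\nabla^g_yu,\qquad\nu=\nabla_x^gd=-\nabla_y^gd,\qquad\Box=\Delta^g_x-\Delta^g_y.$$
Laplacian comparison gives
$$\frac{n-1}d\le\Delta^g_xd,\ \Delta^g_yd\le\frac{n-1}d+C\varepsilon^2E^2d\le\frac nd .$$
In particular, $|\Box d|\le C\varepsilon^2E^3$.

*The main identity.* Let $X=(\nu,\nu)$ and $\mathbf u=(\xi,-\xi')$. These are the gradients of $d$ and $u$ for the indefinite metric $g\oplus(-g)$. The vector field
$$P=(Xu)\mathbf u-\tfrac12(|\xi|^2-|\xi'|^2)X$$
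satisfies
$$\operatorname{div}P=Xu\,\Box u+\operatorname{Hess}d(\mathbf u,\mathbf u)-\tfrac12(|\xi|^2-|\xi'|^2)\Box d .$$
Since $Xd=0$, we have $Pd=(Xu)^2$. Integrating $\operatorname{div}(t^kP)$ gives
$$\int kt^{k-1}(Xu)^2+t^k\operatorname{Hess}d(\mathbf u,\mathbf u)=\int t^k\Big(\tfrac12(|\xi|^2-|\xi'|^2)\Box d-Xu\,\Box u\Big).$$
Here $Xu=\langle\nu,\xi+\xi'\rangle$ and $t^{k-1}\ge t^k/d$. Since $d\ge1\ge\kappa$, (3.4) implies
$$\operatorname{Hess}d(\mathbf u,\mathbf u)\ge c\Big(\frac{|\xi^\perp+\xi'^\perp|^2}d+\kappa|\xi^\perp|^2+\kappa|\xi'^\perp|^2\Big).$$
Young's inequality therefore yields
$$\begin{aligned}\int t^k\Big(\frac{|\xi+\xi'|^2}d&+\kappa|\xi^\perp|^2+\kappa|\xi'^\perp|^2\Big)\\ &\le C\int t^{k+1}|\Box u|^2+C\int t^k|\Box d|\,|\xi+\xi'|\,(|\xi|+|\xi'|).\end{aligned} \tag{4.2}$$

*Radial derivatives.* Integrate the $x$-divergence of $t^{k+1}(\langle\xi,\nu\rangle\xi-\frac12|\xi|^2\nu)$. Using $\operatorname{Hess}_xd\ge0$ and $t\Delta^g_xd\le n$, we get
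$$\frac{k+1-n}2\int t^k|\xi|^2\le(k+1)\int t^k|\xi^\perp|^2+\int t^{k+1}|\Delta_x^gu||\xi|.$$
Hence
$$\int t^k|\xi|^2\le C\int t^k|\xi^\perp|^2+C\int t^{k+2}|\Delta_x^gu|^2,$$
and likewise in $y$. Integrating the $x$-divergence of $t^{k-1}u^2\nu$ gives the Hardy inequality $\int t^{k-2}u^2\le C\int t^k|\xi|^2$.

Insert these bounds in (4.2), noting that $\kappa t\le1$. The last term of (4.2) is absorbed, because $|\Box d|\sqrt{d/\kappa}\le C\varepsilon E^5$. Thus
$$\int\kappa t^{k-2}u^2+t^k\Big(\kappa|\xi|^2+\kappa|\xi'|^2+\frac{|\xi+\xi'|^2}d\Big)\le C\int t^{k+1}\big(|\Delta^g_xu|^2+|\Delta^g_yu|^2\big). \tag{4.3}$$

*Return to Euclidean quantities.* The Christoffel symbols are $O(E)$, so parallel transport has matrix $I+O(E\varepsilon)$. Hence
$$r(x)|Du|\le|\xi+\xi'|+CE\varepsilon|\xi'|.$$
It follows that $\varepsilon^2\int(t^{k-2}u^2+t^k|Du|^2)$ is $\lessapprox$ the left side of (4.3).

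Take $u=pv$ with $p=(r(x)r(y))^{(n-2)/2}$. The formula $\Delta^g=r^n\operatorname{div}r^{2-n}\nabla$ gives
$$\Delta^g_xu=p\,r(x)^2\big(\Delta_xv+O(E^2)v\big),$$
and likewise in $y$. Also $|Dp|\le CEp$, and both $p$ and the volume density are constant on $\mathcal R'$ up to powers of $E$. Since $t\le4E$, we obtain the claimed estimate with an additional term $\varepsilon^2\int t^{k-2}v^2$ on the right. This term is absorbed. ∎

### 4.3 Linearizing the rough equations

Put $\phi_j=\frac12\log\gamma_j$ and $b(x,y)=e^{\phi_1(x)+\phi_2(y)}$. Let $J=J_xJ_y$ be convolution with $\omega_\delta(x)\omega_\delta(y)$.

**Lemma 4.3.** *Let $K$ be a bisolution on $B(x_0,10\delta)\times B(y_0,10\delta)$, where $\delta\le1$, and let $K^*$ be its root mean square there. Put $v=J(bK)$ and $w=Jv$. At $(x_0,y_0)$,*
$$|v-bK|+\delta^2|\mathbf\Delta v|\le C\delta^\alpha K^*,\qquad |\Delta_xv-J(w\Delta\phi_1)|\le C\delta^{2\alpha-2}K^* .$$
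*The second estimate also holds with $\Delta_y$ and $\phi_2(y)$. Here $\Delta\phi_j$ is a distribution.*

*Proof.* Put $\theta=\delta^\alpha$. Rescale to unit scale, centre both balls at $0$, and normalize $K^*=1$ and $\phi_j(0)=0$. Then $\phi_j=O(\theta)$, and $K$ and $\nabla K$ are bounded on $B_9\times B_9$.

Compare $K$, in either variable, with its harmonic replacement in $B_8$. The difference is $O(\theta)$ in $H^1$, and radial mollification fixes harmonic functions. Writing $K-JK=(K-J_xK)+J_x(K-J_yK)$, we see that $K-JK=O(\theta)$ in $L^2_yH^1_x(B_5\times B_5)$. Since $b=1+O(\theta)$, it follows that
$$\|K-w\|_{L^2_yH^1_x(B_1\times B_1)}\le C\theta. \tag{4.4}$$
The difference from the harmonic replacement is also $O(\theta)$ uniformly. Indeed, it has zero boundary values, and its Laplacian is the divergence of a field of size $O(\theta)$. This gives $|v-bK|\le C\theta$.

Let $m(x,y)=\omega(x)\omega(y)$. Test the $x$-equation with $e^{\phi_2}m$ to obtain
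$$\begin{aligned}\Delta_xv(0,0)&=\iint e^{\phi_2}\big[(e^{\phi_1}-1)K\Delta_xm+(e^{2\phi_1}-1)\nabla_xK\cdot\nabla_xm\big]\\&=\iint\phi_1\big(K\Delta_xm+2\nabla_xK\cdot\nabla_xm\big)+O(\theta^2).\end{aligned}$$
The same computation at other centres gives $\Delta_xv=O(\theta)$ on $B_3\times B_3$. So $\Delta_xw=O(\theta)$ on $B_1\times B_1$. Together with (4.4), this yields
$$\Delta_xv(0,0)=\iint\phi_1\Delta_x(mw)+O(\theta^2)=J(w\Delta\phi_1)(0,0)+O(\theta^2).$$
The argument in $y$ is identical. ∎

### 4.4 Proof of Proposition 4.1

*Boundary data.* Put $\mathcal B=e^{2n\lambda}\max\mathcal M_\pm$ and $K_0=K\,\mathbf 1_{\mathcal R\cap\{d>1\}}$. Then
$$|K_0|\le\mathcal B\quad\text{within distance }\varepsilon/10\text{ of }\partial\mathcal R. \tag{4.5}$$
Indeed, by (4.1), $\mathcal M_-$ bounds $|K_0|$ near the faces $|x-y|=\varepsilon$ and $x_n=s_-$, while $\mathcal M_+$ bounds it near $x_n=s_+-1/N$. Near $|x|=2\rho_0$ we have $x\notin\mathcal C$, so $|K_0|\le C(\varepsilon/E)^{2-n}$.

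Set $\beta=n+11$ and
$$A=\sup_{0<h\le1}h^\beta\|K_0\|_{L^2(d>1+h)}.$$
This is finite because $K_0$ is bounded. We will prove that $A\le\varepsilon^{-2}\mathcal B$.

*Scales and norms.* Fix $h\in(0,1]$ and put
$$\delta=h\varepsilon/E^2,\qquad\sigma=h\varepsilon^{1/2},\qquad\mathcal A=h^{-\beta}(A+\varepsilon^{-2}\mathcal B).$$
For integers $0\le i\le6$, define
$$\|f\|_i^2=\int_{d>1+2^{-i}h}\Big(\frac{d-1}h\Big)^{n+3i}|f|^2\,dx\,dy .$$
A dyadic decomposition in $d-1$ gives $\|K_0\|_i\lessapprox h^{-\beta}A$. For $i\le5$, Lemma 4.2 with $R=1+2^{-i-1}h$ and $k=n+3i+2$ gives
$$\|f\|_i\lessapprox\varepsilon h^{3/2}\|\mathbf\Delta f\|_{i+1},\qquad\|Df\|_i\lessapprox\varepsilon h^{1/2}\|\mathbf\Delta f\|_{i+1} \tag{4.6}$$
for smooth $f$ supported in $\mathcal R'$.

Besides $J$, we use mollification along the diagonal at the much larger scale $\sigma$:
$$Sf(x,y)=\int f(x-z,y-z)\,\omega_\sigma(z)\,dz .$$
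Moving $x$ and $y$ by $O(\delta)$ changes $d$ by $O(h/E)$. By (3.3), translating both by the same vector of length at most $\sigma$ changes $d$ by $O(hE^2\varepsilon^{1/2})$. Both changes are much smaller than $h$.

Consequently $J$, $\delta DJ$, $S$, $\sigma DS$ and $\sigma^2D^2S$ are bounded from $\|\cdot\|_{i+1}$ to $\|\cdot\|_i$. So is the root mean square over products of $10\delta$-balls. All functions below are supported in $\mathcal R'$.

*First use of the Morawetz estimate.* Put $v=J(bK_0)$ and $w=Jv$. Consider a point with $d>1+2^{-6}h$, and the product of $10\delta$-balls about it. If this product lies in $\mathcal R$, Lemma 4.3 applies. Otherwise (4.5) applies on the product, and the conclusions of Lemma 4.3 hold trivially with $\delta^{-2}\mathcal B$ in place of $K^*$. Hence, for $i\le5$,
$$\begin{gathered}\|v\|_i\lessapprox\mathcal A,\qquad\|v-bK_0\|_i+\delta^2\|\mathbf\Delta v\|_i\lessapprox\delta^\alpha\mathcal A,\\ \|\Delta_xv-J(w\Delta\phi_1)\|_i\lessapprox\delta^{2\alpha-2}\mathcal A.\end{gathered} \tag{4.7}$$
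The second inequality in (4.6) gives
$$\|Dv\|_4\lessapprox\varepsilon^{\alpha-1}h^{\alpha-3/2}\mathcal A. \tag{4.8}$$
In particular,
$$\|v-Sv\|_0\le C\sigma\|Dv\|_1\lessapprox(\varepsilon h)^{\alpha-1/2}\mathcal A. \tag{4.9}$$

*Cancellation along the diagonal.* Write $\phi=\phi_1(x)$, $f=\phi-\phi_\sigma$ and $e=\phi-\phi_\delta$. On functions of $x$ alone, $D=\nabla$. Therefore, in distributions,
$$\begin{aligned}w\Delta\phi={}&w\Delta\phi_\sigma+D\cdot D(fw)-D\cdot(fDw)\\&-\nabla(\phi_\delta-\phi_\sigma)\cdot Dw-D\cdot(eDw)+e\,D\cdot Dw .\end{aligned}$$
We have
$$|f|+\sigma^2|\Delta\phi_\sigma|\le C\sigma^\alpha,\qquad|e|+\delta|\nabla(\phi_\delta-\phi_\sigma)|\le C\delta^\alpha.$$
Apply $SJ$ to the identity. In the second and third terms, put the outer derivatives on $S$. In the fifth, put the outer derivative on $J$. In the sixth, use $D\cdot Dw=(DJ)\cdot Dv$. Since $\delta\le\sigma$, we obtain
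$$\|SJ(w\Delta\phi)\|_1\le C\sigma^{\alpha-2}\|v\|_4+C\delta^{\alpha-1}\|Dv\|_4 .$$
The same bound holds for $\phi_2(y)$.

*Second use of the Morawetz estimate.* The operator $S$ commutes with $\mathbf\Delta$. By (4.6)–(4.8),
$$\begin{aligned}\|Sv\|_0&\lessapprox\varepsilon h^{3/2}\big(\sigma^{\alpha-2}+\delta^{2\alpha-2}+\delta^{\alpha-1}\varepsilon^{\alpha-1}h^{\alpha-3/2}\big)\mathcal A\\&\lessapprox\big(\varepsilon^{\alpha/2}h^{\alpha-1/2}+\varepsilon^{2\alpha-1}h^{2\alpha-1/2}+(\varepsilon h)^{2\alpha-1}\big)\mathcal A\\ &\lessapprox\varepsilon^{\alpha-1/2}\mathcal A .\end{aligned}$$
Together with (4.7) and (4.9), this gives $\|K_0\|_0\lessapprox\varepsilon^{\alpha-1/2}\mathcal A$. Multiply by $h^\beta$ and take the supremum over $h$:
$$A\le C_1E^{C_2}\varepsilon^{\alpha-1/2}(A+\varepsilon^{-2}\mathcal B).$$
The prefactor is at most $1/2$, so $A\le\varepsilon^{-2}\mathcal B$.

*Conclusion.* Take a pair $(x,y)$ in the supremum on the left side of Proposition 4.1. If it lies outside $\mathcal R$, then $|K(x,y)|\le\max\mathcal M_\pm$. If it lies in $\mathcal R$, then
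$$\psi(x_n)\ge\lambda+N\lambda^{-3/4}-5\ge\lambda+2,$$
so $d(x,y)>3$ by (4.1). Near $\partial\mathcal R$, use (4.5). Elsewhere, the interior estimate on balls of radius $\varepsilon/E^2$ gives $|K(x,y)|\le C(\varepsilon/E^2)^{-n}A$. In all cases, $|K(x,y)|\le e^{C\lambda}\max\mathcal M_\pm$. ∎

### 4.5 Iteration

**Corollary 4.4.** *There is an integer $M>0$ such that $|K(x,y)|\le C|x-y|^{-M}$ near $(0,0)$.*

*Proof.* Enlarge $\lambda_0$ as needed below, and in particular so that $\lambda_0^{-1/2}<a/2$. Put
$$s_\mu(\lambda)=\frac a2+\lambda^{-1/2}-a\sqrt{\lambda/\mu},\qquad\lambda_0\le\lambda\le4\mu .$$
These numbers lie in $[-2a,a]$. We claim that, for suitable constants $A_0$ and $M_0$,
$$\mathcal M(s_\mu(\lambda),\lambda)\le A_0e^{M_0\mu}. \tag{4.10}$$

For $\lambda\le2\lambda_0$, this holds if $A_0$ is large. For $\lambda\ge\mu$ we have $s_\mu(\lambda)<0$, so the bound on $G_2$ gives (4.10) if $M_0\ge4n$. In particular, (4.10) holds whenever $\mu\le2\lambda_0$.

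Let $\theta=\frac12(\sqrt{1+\eta}+\sqrt{1-\eta})<1$. It suffices to deduce the claim for $\mu$ from the claim for $\mu'=\theta^2\mu$. For $2\lambda_0<\lambda<\mu$, put $s_\pm=s_{\mu'}((1\pm\eta)\lambda)$. By the choice of $\theta$ and the strict convexity of $\lambda^{-1/2}$,
$$\frac{s_++s_-}2=s_\mu(\lambda)+c_\eta\lambda^{-1/2}\ge s_\mu(\lambda)+\lambda^{-3/4},$$
where $c_\eta>0$ and $\lambda_0$ is large. Proposition 4.1 gives
$$\mathcal M(s_\mu(\lambda),\lambda)\le A_0e^{C\mu+M_0\theta^2\mu}.$$
This proves (4.10) if $M_0\ge C/(1-\theta^2)$. Taking $\mu=16\lambda$ gives $\mathcal M(a/4,\lambda)\le A_0e^{16M_0\lambda}$. ∎

## 5. Proof of Proposition 2.2

Let $B$ be a ball about $0$ such that Corollary 4.4 holds on $\overline B\times\overline B$.

### 5.1 Transfer operators

Let $u$ be an $L_2$-solution on an open set $O\subset B$. For $x\in O$, choose $\chi\in C_c^\infty(O)$ equal to one near $x$, and put
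$$Tu(x)=\int\gamma_2(y)\big(u(y)\nabla_yK(x,y)-K(x,y)\nabla u(y)\big)\cdot\nabla\chi(y)\,dy. \tag{5.1}$$
The vector field paired with $\nabla\chi$ is divergence free away from $x$. So $Tu(x)$ is independent of $\chi$. Keeping $\chi$ fixed as $x$ varies shows that $Tu$ is an $L_1$-solution on $O$.

For $x\notin\mathcal C$ we have $K(x,\cdot)=G_2(x,\cdot)$, and Green's formula gives $Tu(x)=u(x)$. By unique continuation, $T1=1$ on $B$.

Exchanging the variables defines an operator $T'$ from $L_1$-solutions to $L_2$-solutions. By unique continuation, $T'Tu=u$ whenever $O$ is connected and not contained in $\mathcal C$. This applies to $G_2(\cdot,y)$ and $\nabla_yG_2(\cdot,y)$ on $B\setminus\{y\}$. By Green's formula, every solution is locally a superposition of these functions. Hence
$$T'Tu=u\quad\text{for every local }L_2\text{-solution }u\text{ in }B. \tag{5.2}$$

### 5.2 The order is zero

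**Lemma 5.1.** *On compact subsets of $B\times B$, we have $|K(x,y)|\le C|x-y|^{2-n}$.*

*Proof.* Put $\beta(x)=\operatorname{dist}(x,\partial B)^M$ and
$$H_\rho(x,y)=\beta(x)\beta(y)\,|x-y|^{n-2}\min(1,|x-y|/\rho)^M\,|K(x,y)| .$$
This function extends continuously to $\overline B\times\overline B$ and vanishes on the boundary and on the diagonal. If the lemma fails, then $\max H_\rho\to\infty$ as $\rho\to0$.

Choose maximizers $(x_\rho,y_\rho)$, and put
$$r_\rho=|x_\rho-y_\rho|,\qquad m_\rho=r_\rho^{n-2}|K(x_\rho,y_\rho)|.$$
Then $m_\rho\to\infty$. Corollary 4.4 gives $\max H_\rho\le C\beta(x_\rho)r_\rho^{-M}$, so $r_\rho/\operatorname{dist}(x_\rho,\partial B)\to0$. By maximality, the kernels
$$K_\rho(x,y)=m_\rho^{-1}r_\rho^{n-2}K(x_\rho+r_\rho x,\,x_\rho+r_\rho y)$$
satisfy, on bounded sets,
$$|K_\rho(x,y)|\le(1+o(1))\,|x-y|^{2-n}\max(1,|x-y|^{-M}).$$
Pass to a subsequence. The rescaled coefficients converge to positive constants, and $K_\rho$ converges in $C^1_{\rm loc}$ off the diagonal to a separately harmonic function $K_\infty$. The limit is nonzero, since $|K_\infty(0,e)|=1$ for some unit vector $e$.

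Let $T_\rho,T_\rho'$ be the operators defined by $K_\rho$ and the rescaled coefficients. By (5.2), $T_\rho'T_\rho=m_\rho^{-2}I$. An entire harmonic function is a $C^1_{\rm loc}$ limit, in any ball, of solutions of the rescaled equations: solve their Dirichlet problems with its boundary values. Passing to the limit in (5.1) gives
$$T'_\infty T_\infty u=0\quad\text{for every entire harmonic }u. \tag{5.3}$$

The function $K_\infty(x,\cdot)$ decays at infinity and has a pole of bounded order at $x$. It is therefore a finite multipole sum,
$$K_\infty(x,y)=\sum_{k\le M}\big(p_k(x,\partial)\Phi\big)(x-y).$$
Here $\Phi$ is the Newton kernel and $p_k(x,\cdot)$ is a homogeneous harmonic polynomial of degree $k$. Its coefficients are real analytic in $x$, because $K_\infty$ is jointly harmonic.

By Green's formula, $T_\infty$ is a positive constant times $\sum p_k(x,\partial)$. Similarly, $T_\infty'$ is a positive constant times a nonzero operator $\sum q_k(x,\partial)$ of the same form. Let $p$ and $q$ be the highest-order terms that do not vanish identically. By analyticity, there is $x$ at which both $p(x,\cdot)$ and $q(x,\cdot)$ are nonzero.

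Apply (5.3) to $e^{\tau\zeta\cdot x}$, where $\zeta\in\mathbb C^n$ and $\zeta\cdot\zeta=0$. The highest power of $\tau$ gives $p(x,\zeta)q(x,\zeta)=0$ on this cone. For $n\ge3$, the polynomial $\zeta\cdot\zeta$ is irreducible, so it divides one of the two factors. But it divides no nonzero harmonic polynomial. This contradiction proves the lemma. ∎

### 5.3 Equality of the coefficients

Let $u$ be a local $L_2$-solution. Apply (5.1) to $u-u(x)$, with a cutoff at scale $r$ about $x$. Lemma 5.1, interior estimates and $T1=1$ give $|Tu(x)-u(x)|\le Cr$. Hence $Tu=u$, and $u$ also solves $L_1u=0$.

Put $f=\gamma_1/\gamma_2$ and $F=\gamma_2\nabla u$. Both are $C^\alpha$, and $\operatorname{div}F=\operatorname{div}(fF)=0$. Therefore
$$F(x)\cdot\nabla f_\delta(x)=\int(f(y)-f(x))(F(x)-F(y))\cdot\nabla\omega_\delta(x-y)\,dy=O(\delta^{2\alpha-1}).$$
Near any point there are $n$ solutions with independent gradients: solve on a small ball with the coordinate functions as boundary data. Thus $\nabla f_\delta\to0$ locally uniformly, and $f$ is constant on $B$. It equals one outside $\mathcal C$. This proves Proposition 2.2 and Theorem 1. ∎

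## 6. Proof of Theorem 2

### 6.1 Failure of unique continuation

**Proposition 6.1.** *On $\mathbb R^3$, with coordinates $(x_1,x_2,t)$, there are real functions $\gamma_0\in\bigcap_{\alpha<1/2}C^\alpha$, $q\in L^\infty$ and $u\in C^\infty$ such that*
$$\tfrac12\le\gamma_0\le2,\qquad\operatorname{div}(\gamma_0\nabla u)=qu,\qquad\operatorname{supp}u=\{t\le0\}.$$

*Proof.* For a large integer $j$, put
$$\lambda=(1+1/j)^2,\qquad\varepsilon=j^{-1}\log^3j,\qquad\gamma^*=1+\varepsilon\cos2\lambda x_2 .$$
We first build a block that converts $e^{-t}\cos x_1$ into a multiple of $e^{-\lambda t}\cos\lambda x_2$. All $O(\cdot)$ bounds on functions hold in every fixed $C^m$ norm, uniformly in $j$. Fix a smooth step $\chi$ with $0\le\chi\le1$, equal to zero for $t\le0$ and to one for $t\ge1$.

*Stationary modes.* Consider functions even in both $x_1$ and $x_2$, and the two translations $x_1\mapsto x_1+\pi$ and $x_2\mapsto x_2+\pi/\lambda$. Let $\mathcal X_i$ consist of those that change sign under the $i$th translation and are invariant under the other.

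For $\gamma\in\{1,\gamma^*\}$, consider the eigenvalue problem $-\operatorname{div}(\gamma\nabla f)=\mu^2\gamma f$ in $\mathcal X_i$. Each eigenfunction gives a solution $e^{-\mu t}f$. For $\gamma=1$, the lowest eigenfunctions are $\cos x_1$ and $\cos\lambda x_2$, and all other eigenvalues satisfy $\mu^2\ge5$. By min-max, for $\gamma^*$ the lowest value of $\mu$ in each class is $1+O(\varepsilon)$, and all others exceed $2$.

For $\gamma^*$, the lowest mode in $\mathcal X_1$ is still $e^{-t}\cos x_1$. In $\mathcal X_2$ it is $e^{-\mu_*t}f_*$, where $f_*=\cos\lambda x_2+O(\varepsilon)$ by the spectral gap. Testing the Rayleigh quotient with $\cos\lambda x_2$ gives
$$\mu_*^2\le\lambda^2\,\frac{2-\varepsilon}{2+\varepsilon},\qquad\text{so}\qquad\mu_*\le1-\varepsilon/3 .$$

*Switching the coefficient.* Let $\{\gamma^-,\gamma^+\}=\{1,\gamma^*\}$ and $\gamma=(1-\chi)\gamma^-+\chi\gamma^+$. Let $e^{-\mu_\pm t}f_\pm$ be the lowest modes for $\gamma^\pm$ in one class $\mathcal X_i$. The function
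$$(1-\chi)e^{-\mu_-t}f_-+\chi e^{-\mu_+t}f_+$$
solves the equation up to an $O(\varepsilon)$ error supported in $0\le t\le1$.

The energy is coercive in this symmetry class on the periodic cylinder. So the Lax–Milgram lemma and interior estimates provide an exact solution, with a correction of finite energy and size $O(\varepsilon)$. Expanding the correction in eigenfunctions on the two ends shows that this solution equals
$$e^{-\mu_-t}\big(f_-+O(e^{-|t|/2})\big)\quad(t\le-1),\qquad c\,e^{-\mu_+t}\big(f_++O(e^{-t/2})\big)\quad(t\ge2),$$
where $c=1+O(\varepsilon)$. Cut off the two remainders on unit intervals at $|t|\approx8\log j$. We obtain a transition of length $O(\log j)$ between the two pure modes, with relative error $O(j^{-4})$.

*Exchanging the modes.* With $\gamma=\gamma^*$, use
$$(1-\chi(t-l))e^{-t}\cos x_1+j^{-4}\chi(t)e^{-\mu_*t}f_*,\qquad l=\frac{8\log j}{1-\mu_*}\le\frac{24j}{\log^2j}.$$
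Each cutoff acts where its mode is smaller than the other by a factor $O(j^{-4})$.

Now concatenate three stages, matching their amplitudes: switch from $1$ to $\gamma^*$ in $\mathcal X_1$, exchange the modes, and switch back to $1$ in $\mathcal X_2$. Call the resulting pair $(\gamma,v)$.

*Turning the error into a potential.* The error $F=Lv$ is supported in six disjoint slabs of unit thickness. In each slab, after dividing $v$ by a constant,
$$v=O(1),\qquad v^2+|\nabla v|^2\ge c>0,\qquad F=O(j^{-4}).$$
Put $w=F/(2\gamma(v^2+|\nabla v|^2))$ in these slabs and $w=0$ elsewhere. Direct calculation gives
$$L(v-v^2w)=v\big(2\gamma vw-2wF-4\gamma\nabla v\cdot\nabla w-vLw\big).$$
Thus $u_j=v(1-vw)$ solves $Lu_j=q_ju_j$ with $q_j=O(j^{-4})$.

Translate this block so that it occupies $0\le t\le l_j$, with $\gamma=1$ and a pure mode near each end. We have $l_j\to\infty$ and $l_j\le Cj/\log^2j$. With initial amplitude one, $u_j=O(e^{-t/2})$ on the block. In particular, the final amplitude is at most $1/2$.

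*Stacking the blocks.* Shrink block $j$ by the factor $j^{-2}$. Its input frequency is then $j^2$, and its output frequency is $(j+1)^2$. Stack the blocks for $j\ge j_0$, matching amplitudes and alternating the roles of $x_1$ and $x_2$.

Their total thickness is at most $C\sum(j\log^2j)^{-1}<\infty$, so we may arrange that they accumulate at $t=0$. Before the first block, use its initial harmonic mode. For $t\ge0$, put $\gamma_0=1$ and $u=q=0$.

On block $j$,
$$|q|\le C,\qquad|\nabla^mu|\le C_m2^{-j}j^{2m},\qquad|\gamma_0-1|+j^{-2}|\nabla\gamma_0|\le Cj^{-1}\log^3j .$$
Hence $u$ is smooth, and the equation holds across $t=0$. The disjointly supported pieces of $\gamma_0-1$ have $C^\alpha$ norms $O(j^{2\alpha-1}\log^3j)$, which are bounded for every $\alpha<1/2$.

In $\{t<0\}$ the coefficients are smooth. Classical unique continuation shows that $u$ vanishes on no open subset of that half-space. ∎

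### 6.2 Two conductivities with the same local data

Extend the functions of Proposition 6.1 to $\mathbb R^n$, independently of the additional variables. On a sufficiently small ball $B_*$ about $0$, the problem
$$\operatorname{div}(\gamma_0\nabla c)=qc,\qquad c|_{\partial B_*}=1,$$
has a solution with $1/2\le c\le2$, and $c\in C^1(B_*)$. For small $\theta>0$, the function $H=1+\theta u/c$ is positive and satisfies
$$\operatorname{div}(c^2\gamma_0\nabla H)=\theta\operatorname{div}\big(\gamma_0(c\nabla u-u\nabla c)\big)=0 .$$

Choose a small ball $B$ centred at a point of $\partial\Omega\setminus\overline\Gamma$, with $\overline B\cap\overline\Gamma=\emptyset$. Invert about a point of $\partial B\setminus\overline\Omega$ and apply a similarity. This gives a Möbius map $\Psi$ with
$$\Psi(B)=\{t<0\},\qquad\Psi(\overline\Omega)\subset B_*.$$
Define
$$\gamma_1=|\Psi'|^{n-2}(c^2\gamma_0)\circ\Psi,\qquad h=H\circ\Psi,\qquad\gamma_2=h^2\gamma_1 .$$
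Both conductivities are positive and belong to $C^\alpha(\overline\Omega)$ for every $\alpha<1/2$. The function $h\in C^1(\overline\Omega)$ solves $L_1h=0$, equals one outside $B$, and is not identically one in $\Omega$. So $\gamma_1\ne\gamma_2$.

Let $v\in H^1(\Omega)$ have trace supported in $\Gamma$. Then
$$\int_\Omega\gamma_1|\nabla(hv)|^2-\int_\Omega\gamma_2|\nabla v|^2=\int_\Omega\gamma_1\nabla h\cdot\nabla(hv^2).$$
Choose a cutoff $\chi$ equal to one near $\overline B$ and to zero near $\overline\Gamma$. On the right we may replace $hv^2$ by $\chi hv^2\in W^{1,1}_0(\Omega)$, so the integral vanishes.

The map $v\mapsto hv$ is a bijection of the set of $H^1$ functions with a given trace supported in $\Gamma$. Minimizing over that set gives $\Lambda^\Gamma_{\gamma_1}=\Lambda^\Gamma_{\gamma_2}$. ∎
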